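\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\sL}{\mathscr L}
\newcommand{\su}{\mathsf u}
\newcommand{\sk}{\mathsf k}
\newcommand{\sq}{\mathsf q}
\newcommand{\sJ}{\mathsf J}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\title[Universality of the critical disordered pinning measure]{Universality of the critical disordered pinning measure and wetting of a random wall in the planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

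\begin{document}

\begin{abstract}
We consider pinning models with return exponent $1/2$ in which the weight of an excursion is an arbitrary function of the environment along it. Suppose that the weights are nearly deterministic in $L^p$ for some $p>2$, and let $L$ be the length at which the fluctuations of the partition function reach order one. We prove that on this scale the partition functions always converge to the critical disordered pinning measure of Wei and Yu. For bounded disorder, the critical point is shifted by an amount of order $L^{-1/2}$. The result applies to the interface of the planar Ising model with any coupling $J>J_c$ and random boundary fields of variance $\sigma^2\to0$. There we obtain the scaling limit and show that the quenched and annealed wetting points differ by $\exp\{-(\pi e^{-2J}/8+o(1))/\sigma^2\}$. We also obtain the scaling limit of the random walk pinning model in dimension three.
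\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
A pinning model describes an interface that collects random rewards when it touches a line. The contacts form a renewal process whose gaps have a law $K(n)\approx n^{-1-\alpha}$. The Harris criterion predicts that weak disorder changes the transition if $\alpha>1/2$ and does not if $\alpha<1/2$. The undecided value $\alpha=1/2$ is that of wetting in two dimensions. In this case Forgacs, Luck, Nieuwenhuizen and Orland \cite{FLNO} argued that the quenched and annealed critical points agree, while Derrida, Hakim and Vannimenus \cite{DHV} predicted an exponentially small difference. For a renewal with i.i.d.\ rewards on the sites, the second prediction was proved in \cite{GLT}, and the exponential rate was found in \cite{BL}.

The scaling limits of this site model are also known. Caravenna, Sun and Zygouras \cite{CSZ17} found a transition when the variance of the rewards is of order $1/\log N$, where $N$ is the length of the system. Wei and Yu \cite{WY} treated the critical window, adapting the construction of the critical 2d stochastic heat flow \cite{CSZ23}. For the zero set of a random walk, they showed that the point-to-point partition functions converge to a random measure $\sL^\vartheta$, $\vartheta\in\mathbb R$, on $\Delta=\{(s,t):s\le t\}$. This is the \emph{critical disordered pinning measure} (CDPM).

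Their proof rests on an explicit multilinear expansion in the rewards. The systems that motivate the theory have no such expansion. An Ising interface has overhangs and interacts with the surrounding spins, so its weight depends nonlinearly on all the boundary fields. In the random walk pinning model, the weight of an excursion depends on the whole environment along it, and new disorder enters at every scale. We ask whether the CDPM describes marginal pinning in general. We show that it does.

\subsection{Pinning with general disorder and its weak coupling limit}
Fix $p>2$ and a probability $K$ on $\{1,2,\dots\}$ with $K(n)>0$ for all $n$ and $K(n)\sim c_Kn^{-3/2}$, $c_K>0$. Let $(\omega_n)_{n\in\Z}$ be i.i.d.\ with values in any measurable space. A \emph{weight field} is a family
\[
W(m,n)=F_{n-m}(\omega_{m+1},\dots,\omega_n)\ge0,\qquad m<n,
\]
where the $F_n$ are arbitrary measurable functions. It is \emph{$\eps$-admissible} if
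\begin{equation}\label{adm}
\|W(0,n)-K(n)\|_p\le\eps K(n)\quad\text{for all }n\ge1,\qquad \sum_{n\ge1}\E W(0,n)=1 .
\end{equation}
The first condition says that the disorder is weak. The second places the model at its annealed critical point. The partition functions are $Z(m,m)=1$ and
\[
Z(m,n)=\sum_{r\ge1}\ \sum_{m=n_0<\dots<n_r=n}\ \prod_{i=1}^rW(n_{i-1},n_i).
\]
With $\kappa=\sqrt{2\pi}\,c_K$, we rescale them into a random measure on $\Delta$,
\[
\cZ_N=\kappa N^{-3/2}\sum_{m\le n}Z(m,n)\,\delta_{(m/N,n/N)} .
\]
Measures carry the vague topology. We define the \emph{correlation length} by
\begin{equation}\label{L}
L=\inf\{N:\Var S_N\ge(\E S_N)^2\}\in\mathbb N\cup\{\infty\},\qquad S_N=\sum_{1\le m\le n\le N}Z(m,n).
\end{equation}

\begin{theorem}\label{T1}
There is a universal constant $\vartheta_*$ with the following property. Let $W_j$ be $\eps_j$-admissible weight fields with $\eps_j\to0$. Then $L_j\to\infty$. If $N_j\to\infty$ and $N_j/L_j\to r\in(0,\infty)$, then $\cZ_{N_j}$ converges in distribution to the CDPM $\sL^{\vartheta_*+\log r}$. If instead $N_j/L_j\to0$, the limit is $(2\pi(t-s))^{-1/2}\,ds\,dt$.
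\end{theorem}

\begin{remark}
The model of \cite{WY} is the case $W(m,n)=K(n-m)e^{\beta\omega_n}/\E e^{\beta\omega_n}$. In general \eqref{adm} does not determine the size of $L$, which can be infinite. Theorem~\ref{T1} says that $L$ is the only feature of the disorder that survives in the limit.
\end{remark}

The same length controls the phase transition. Let $Z_h$ be the partition function with weights $e^hW$.

\begin{theorem}\label{T2}
There are $c,C,\eps_0>0$, depending only on $K$ and $p$, such that the following holds. Let $W$ be $\eps_0$-admissible, with $\frac12\le W(0,n)/K(n)\le2$ a.s.\ for all $n$.
\begin{itemize}
\item[(i)] If $h>CL^{-1/2}$, then $\liminf_n n^{-1}\log Z_h(0,n)>0$ a.s.
\item[(ii)] If $L<\infty$ and $h\le cL^{-1/2}$, then $\sum_nZ_h(0,n)<\infty$ a.s.
\end{itemize}
\end{theorem}

\subsection{The Ising model and the random walk pinning model}
Consider spins $s_v=\pm1$ on $\Z\times\{1,2,\dots\}$ with formal Boltzmann weight
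\[
\exp\Big(J\sum_{v\sim v'}s_vs_{v'}+\sum_xH_xs_{(x,1)}\Big),\qquad H_x=H+\sigma\omega_x>0 .
\]
Here $\sinh2J>1$, so we are below the bulk critical temperature. The $\omega_x$ are i.i.d.\ with a fixed bounded law of mean $0$ and variance $1$. Reversing the fields on $(m,n]$ forces an interface from $m$ to $n$. Its normalized partition function is
\[
G(m,n)=e^{\tau(n-m)}\Big\langle\exp\Big(-2\sum_{m<x\le n}H_xs_{(x,1)}\Big)\Big\rangle^+,
\]
where $\langle\cdot\rangle^+$ is the plus state and $\tau=2J+\log\tanh J$ is the surface tension. The interface is bound to the wall when $G(0,n)$ grows exponentially. For $\sigma=0$, Abraham \cite{Ab} showed that this happens exactly for $H<H_w$, where
\[
\cosh2H_w=\cosh2J-e^{-2J}\sinh2J .
\]
Let $H_q(\sigma)$ be the supremum of the $H$ for which $\limsup n^{-1}\log G(0,n)>0$ a.s. Define $H_a(\sigma)$ in the same way from $\E G(0,n)$. At $H=H_a(\sigma)$, define $L(\sigma)$ by \eqref{L} with $G$ in place of $Z$.

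\begin{theorem}\label{T3}
As $\sigma\to0$, we have $H_a(\sigma)=H_w+O(\sigma^2)$ and
\[
\sigma^2\log L(\sigma)\to\frac\pi4e^{-2J},\qquad H_a(\sigma)-H_q(\sigma)\asymp L(\sigma)^{-1/2}.
\]
If $H=H_a(\sigma)$ and $N/L(\sigma)\to r\in(0,\infty)$, then
\[
\frac{\sqrt{\sinh\tau}}{2\sinh2J}\,N^{-3/2}\sum_{m\le n}G(m,n)\,\delta_{(m/N,n/N)}\ \Longrightarrow\ \sL^{\vartheta_*+\log r}.
\]
\end{theorem}

Next, let $X$ and $Y$ be independent walks on $\Z^3$. At each step they jump to a uniform neighbor with probability $1/2$ and $\rho$ respectively, and otherwise stay put. In the random walk pinning model, $Y$ is the disorder and
\[
Z^Y_\beta(m,n)=\mathbf E^X\Big[e^{\beta\sum_{m<i\le n}\mathbf 1\{X_i=Y_i\}}\mathbf 1\{X_n=Y_n\}\,\Big|\,X_m=Y_m\Big].
\]
The annealed critical point $\beta_a$ is given by $(e^{\beta_a}-1)\sum_{n\ge1}\PP(X_n=Y_n)=1$, where $X_0=Y_0$. Dimension three is marginal for this model; see \cite{BT,BS}, which prove a shift of the critical point for closely related versions.

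\begin{theorem}\label{T4}
For $m<n$, the quantities $(1-e^{-\beta_a})Z^Y_{\beta_a}(m,n)$ are the partition functions of an $O(\rho^{1/3})$-admissible weight field, with $p=3$ and a fixed $K$. For small $\rho$ its correlation length satisfies $L\le e^{C/\rho}$. In particular, $\cZ_N\Rightarrow\sL^{\vartheta_*+\log r}$ when $\rho\to0$ and $N/L\to r\in(0,\infty)$.
\end{theorem}

\subsection{Contributions and discussions}
The closest results beyond \cite{WY} concern the stochastic heat flow. Tsai \cite{Ts} characterized that flow by its first four moments. This was used in \cite{DHP,CRW} to treat environments that are independent in time and correlated in space. Those papers locate the critical window through a two-particle operator and then compute the limits of the higher moments. Under \eqref{adm} there is no such operator, and none of the moments beyond the first can be computed. The new points are the following.
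\begin{itemize}
\item One variance controls the $L^p$ norm of the whole system, uniformly over admissible models (Theorem~\ref{mom}). This replaces the many-particle estimates of \cite{CSZ23,WY}.
\item The limiting second moment is forced by the renewal property (Proposition~\ref{second}). This gives a characterization of the CDPM in which only the mean is prescribed.
\item To our knowledge, Theorem~\ref{T3} gives the first critical scaling limit with marginally relevant disorder for a lattice spin system. It also establishes the prediction of \cite{DHV}, with its exact exponential rate, without the solid-on-solid approximation.
\end{itemize}
Several ideas come from elsewhere. Exchanging time blocks in Lindeberg's method is due to Tsai \cite{Ts}, who also remarks that two moments and an $L^p$ bound should suffice. Equation \eqref{Veq} is an integrated form of a renewal identity in \cite{CSZ19}. Theorem~\ref{T2}(ii) uses fractional moments and coarse graining as in \cite{DGLT,GLT}, and a size-biasing argument in the spirit of \cite{BCT}. Cut points are a standard tool of Ornstein--Zernike theory \cite{CIV}.

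We do not determine $L$ to leading order in either application. We find the asymptotics of $\log L$ for the Ising model, and only an upper bound for the random walk pinning model.

\section{Proof Outlines, Notations and Tools}

\subsection{Proof outlines}
We cut an interval into a large fixed number of blocks. To first order, the fluctuation of $Z$ is a sum of one contribution per block. A martingale inequality bounds the $L^p$ norm of this sum by a block variance plus a small multiple of a block $L^p$ norm. Hence $L^p$ norms stay small for as long as that variance does (Section~\ref{S3}).

In the limit, the disorder carried by a single long excursion disappears. Every limit point therefore has an exact renewal property. This property determines its variance up to one parameter, and the variance determines its law (Section~\ref{S4}). Theorem~\ref{T2} follows once we know that the CDPM vanishes as $\vartheta\to\infty$ (Section~\ref{S5}). In Sections~\ref{S6} and~\ref{S7} we represent the two applications by admissible weight fields and estimate $L$.

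\subsection{Notations}
We may assume $p\le3$ and $\eps\le1/2$. Constants $c,C$ may change from line to line. In Section~\ref{S3} they depend only on $K$ and $p$, unless a subscript says otherwise. Fix $a<1$ such that
\[
b:=2a-\tfrac32>\tfrac1p .
\]
In particular $a>3/4$ and $p(a-\frac12)>1$. Put
\[
k(n)=\E W(0,n),\qquad u(n)=\E Z(0,n),\qquad q(y)=\sum_{x\ge y}k(x),
\]
and let $D(m,n)=Z(m,n)-u(n-m)$ and $\widetilde W(m,n)=W(m,n)-k(n-m)$. Then $u$ is the renewal function of $k$, $|k-K|\le\eps K$, and
\begin{equation}\label{qu}
\sum_{y=1}^nq(y)u(n-y)=1,\qquad n\ge1 .
\end{equation}
If we attach $\omega_n$ to the bond $(n-1,n)$, the setting is symmetric under reflection.

\subsection{Tools}
For $d\ge0$ and $y\ge1$, let $e(d,y)=\sum_{x=0}^du(d-x)k(x+y)$. This is the probability that $y$ is the first positive point of a renewal started at $-d$. The next lemma is proved in Appendix~\ref{AA}.

\begin{lemma}\label{ren}
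\begin{itemize}
\item[(i)] $u(n)\le C(1+n)^{-1/2}$, and $\kappa\sqrt{2\pi n}\,u(n)\to1$ as $n\to\infty$ and $\eps\to0$ jointly.
\item[(ii)] $e(d,y)\le C(1+d)^{-1/2}y^{-1/2}$.
\item[(iii)] For every $\eta>0$ there is $M_0$ such that $|e(d,y)-u(d)q(y)|\le\eta(1+d)^{-1/2}y^{-1/2}$ for all $d\ge M_0y$ and all sufficiently small $\eps$.
\end{itemize}
\end{lemma}

For martingale differences $\xi_i$ in a filtration $(\mathcal G_i)$, the Burkholder--Rosenthal inequality \cite{Bu} states that
\begin{equation}\label{BR}
\Big\|\sum_i\xi_i\Big\|_p\le C\Big\|\sum_i\E[\xi_i^2|\mathcal G_{i-1}]\Big\|_{p/2}^{1/2}+C\Big(\sum_i\|\xi_i\|_p^p\Big)^{1/p}.
\end{equation}
The right side is at most $C(\sum_i\|\xi_i\|_p^2)^{1/2}$.

\section{Moment estimates}\label{S3}

Let $I$ be an interval of $\Z$ with $|I|$ sites. For $m\in I$, let $y(m)\ge1$ be its rank from the left and $x(m)\ge1$ its rank from the right.
\begin{itemize}
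\item A \emph{left test} on $I$ is a family $(\varphi_m)_{m\in I}$ such that $\varphi_m$ is a function of $(\omega_i)_{i\le m}$ and $\|\varphi_m\|_p\le y(m)^{-a}$.
\item A \emph{right test} on $I$ is a family $(\psi_n)_{n\in I}$ such that $\psi_n$ is a function of $(\omega_i)_{i>n}$ and $\|\psi_n\|_p\le x(n)^{-a}$.
\end{itemize}
Tests are allowed to be random so that the weight of an excursion leaving $I$ can serve as one. Write $\langle\varphi,X\psi\rangle_I=\sum_{m\le n\in I}\varphi_mX(m,n)\psi_n$ and set
\[
\delta(N)=\sup\big\{|I|^b\|\langle\varphi,D\psi\rangle_I\|_p:\ |I|\le N,\ \varphi\text{ a left test},\ \psi\text{ a right test}\big\}.
\]
The effective strength of the disorder at scale $N$ is
\[
g(N)=\frac1N\E T_{[1,N]}^2,\qquad T_I=\sum_{m\le n\in I}q(y(m))D(m,n)q(x(n)).
\]
Since $q(y)\le C|I|^{a-1/2}y^{-a}$ for $y\le|I|$, we have $\|T_I\|_p\le C|I|^{1/2}\delta(|I|)$.

\begin{theorem}\label{mom}
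There are $g_0,\eps_1>0$ such that, with $L_0=\inf\{N:g(N)>g_0\}$, every $\eps_1$-admissible field satisfies
\[
\delta(N)\le\exp\{C(1+N/L_0)\}\qquad\text{for all }N .
\]
\end{theorem}

Split $I$ into consecutive blocks whose lengths lie in $[\ell/2,2\ell]$. Decompose each chain $n_0<\dots<n_r$ by the blocks it visits. Then write $Z=u+D$ inside blocks and $W=k+\widetilde W$ between blocks. This expresses $\langle\varphi,Z\psi\rangle_I$ as a sum of \emph{words} $\langle\varphi,X_1Y_1X_2\cdots Y_{r-1}X_r\psi\rangle$. Each $X_i\in\{u,D\}$ is restricted to a visited block, and $Y_i\in\{k,\widetilde W\}$ joins it to the next visited block. The words without $D$ and $\widetilde W$ add up to $\langle\varphi,u\psi\rangle_I$.

\begin{lemma}\label{word}
Let $\delta$ be the value of $\delta(\cdot)$ at the largest block length. A word with $r$ blocks, $r_1$ letters $D$ and $r_2$ letters $\widetilde W$ has $L^p$ norm at most $C^r\ell^{-b}\delta^{r_1}\eps^{r_2}$.
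\end{lemma}

\begin{proof}
Tests on $I$ restrict to tests on each block. On one block, $\|\langle\varphi,D\psi\rangle\|_p\le C\ell^{-b}\delta$. Also $\|\langle\varphi,u\psi\rangle\|_p\le C\ell^{-b}$, by Lemma~\ref{ren}(i) and the independence of $\varphi_m$ and $\psi_n$ for $m\le n$. If $n$ lies in block $i$ and $m$ in block $i'>i$, with ranks taken in those blocks, then $m-n\ge c(i'-i)(x(n)+y(m))$. Since $a>3/4$,
\begin{equation}\label{jump}
K(m-n)\le C(i'-i)^{-3/2}\ell^b\,x(n)^{-a}y(m)^{-a}.
\end{equation}
So for fixed $m$, the family $k(m-\cdot)$ is $C\ell^by(m)^{-a}$ times a right test, and $\widetilde W(\cdot,m)$ is $C\eps\ell^by(m)^{-a}$ times a right test. It follows that $m\mapsto\langle\varphi,X_1Y_1(\cdot,m)\rangle$ is a multiple of a left test on the second visited block. The multiple is $C$, with an extra $\delta$ if $X_1=D$ and an extra $\eps$ if $Y_1=\widetilde W$. Now iterate.
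\end{proof}

\begin{proof}[Proof of Theorem~\ref{mom}]
Let $I=[1,N]$ with $2\le N\le L_0$, and suppose that $\delta:=\delta(N-1)\le1$. We will find $C_0\ge1$, independent of $g_0$, such that for small $\eps$ and all tests
\begin{equation}\label{step}
N^b\|\langle\varphi,D\psi\rangle_I\|_p\le\tfrac12\delta+C_0(\sqrt{g_0}+\delta^2+\eps).
\end{equation}
Grant this, and take $\sqrt{g_0}+\eps_1\le(4C_0)^{-2}$. Since $\delta(1)=0$, induction gives $\delta(N)\le(4C_0)^{-1}$ for $N\le L_0$. Lemma~\ref{word} with two blocks gives $\delta(2N)\le C(1+\delta(N))^2$ for all $N$. Iterating this bound from $L_0$ proves the theorem.

To prove \eqref{step}, let $M$ be a large power of two. If $N<M$, use blocks of one site, on which $D=0$. Lemma~\ref{word} then gives the bound $C_M\eps$. Otherwise put $\ell=N/M$ and split $I$ into blocks $I_i=(t_{i-1},t_i]$, $1\le i\le M$, of length $\lfloor\ell\rfloor$ or $\lceil\ell\rceil$. The words with a $\widetilde W$ or at least two $D$'s contribute at most $C_MN^{-b}(\eps+\delta^2)$. It remains to bound the words with one $D$ and no $\widetilde W$.

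\medskip\noindent\textbf{Step 1: the linear terms.}
These words add up to $\sum_{j\le i\le j'}X_{jij'}$, where $X_{jij'}=\langle\varphi^{ji},D\psi^{ij'}\rangle_{I_i}$. Here $\varphi^{ii}$ is the restriction of $\varphi$ to $I_i$,
\[
\varphi^{ji}_{t_{i-1}+y}=\sum_{m\in I_j}\varphi_m\,e(t_{i-1}-m,y)\qquad\text{for }j<i,
\]
and $\psi^{ij'}$ is defined by reflection. For $j<i$ put $c_{ji}=\sum_{m\in I_j}\varphi_mu(t_{i-1}-m)$, and define $c'_{ij'}$ by reflection. Set
\[
\alpha_{ji}=j^{-a}(i-j+1)^{-1/2},\qquad \alpha'_{ij'}=(M+1-j')^{-a}(j'-i+1)^{-1/2}.
\]
For $j<i$ we have $\sum_{m\in I_j}m^{-a}(1+t_{i-1}-m)^{-1/2}\le C\ell^{1/2-a}\alpha_{ji}$. So by Lemma~\ref{ren}, $\|c_{ji}\|_p\le C\ell^{1/2-a}\alpha_{ji}$, and $\varphi^{ji}$ is $C\alpha_{ji}$ times a left test on $I_i$. The latter also holds for $j=i$, because $t_{i-1}+y\ge ciy$.

Fix $\eta>0$ and take $M_0$ from Lemma~\ref{ren}(iii). Call $(j,i,j')$ \emph{far} if $i-j$ and $j'-i$ both exceed $4M_0+1$. In that case $\varphi^{ji}-c_{ji}q$ is $C\eta\alpha_{ji}$ times a left test, and likewise on the right. Therefore
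\begin{equation}\label{split}
X_{jij'}=\mathbf 1_{\rm far}\,c_{ji}T_{I_i}c'_{ij'}+X'_{jij'},\qquad
\|X'_{jij'}\|_p\le C\ell^{-b}\delta\,\alpha_{ji}\alpha'_{ij'}(\eta+\mathbf 1_{\rm not\ far}).
\end{equation}
The terms with $j=i=j'$ have total norm at most $C\ell^{-b}\delta M^{1-2a}=CN^{-b}M^{-1/2}\delta$.

\medskip\noindent\textbf{Step 2: martingales.}
The remaining sum is not a martingale in $i$, since both tests are random. For $j<j'$, let $P$ be the smallest dyadic interval of block indices that contains both. Then $j$ lies in its left half $P^-$ and $j'$ in its right half $P^+$. Fix $P$. By reflection it suffices to treat the terms with $i\in P^-$.

Let $t$ be the last site covered by $P^-$, and let $\mathcal G_i=\sigma(\omega_s:s\le t_i\text{ or }s>t)$. Each $X_{jij'}$ under consideration is $\mathcal G_i$-measurable. It has mean zero given $\mathcal G_{i-1}$, because $D(m,n)$ is centered and independent of the variables outside $(m,n]$. Moreover, $T_{I_i}$ is centered and independent of $\mathcal G_{i-1}$, while $c_{ji}$ and $c'_{ij'}$ are $\mathcal G_{i-1}$-measurable and independent of each other. So after summing over $j$ and $j'$, both parts of \eqref{split} are martingale differences in $i$.

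Let $|P|=2n$. Suppose that $P$ is the $r$-th dyadic interval of this size from the left and the $r'$-th from the right, and that $i$ has rank $x$ in $P^-$. Then
\[
\sum_{j\in P^-,\,j\le i}\alpha_{ji}\le Cr^{-a}x^{1/2-a},\qquad \sum_{j'\in P^+}\alpha'_{ij'}\le Cr'^{-a}n^{1/2-a}.
\]
As a function of $x\le n$, the product of these bounds has $\ell^2$ norm at most $C(rr')^{-a}n^{-b}$. Its $\ell^p$ norm gains a further factor $n^{a-1}$, because $p(a-\frac12)>1$.

If we restrict to $i-j\le4M_0+1$, the first bound improves to $C_\eta r^{-a}x^{-a}$. If we restrict to $j'-i\le4M_0+1$, the second improves to $C_\eta r'^{-a}n^{-a}$. In either case the $\ell^2$ norm gains a factor $C_\eta n^{a-1}$.

Now apply \eqref{BR} to each part of \eqref{split}. Use $\|T_{I_i}\|_2\le\sqrt{2\ell g_0}$ and $\|T_{I_i}\|_p\le C\sqrt\ell\,\delta$. The contribution of $P$ has norm at most
\[
C(n\ell)^{-b}(rr')^{-a}\big(\sqrt{g_0}+\eta\delta+C_\eta n^{a-1}\delta\big).
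\]

\medskip\noindent\textbf{Step 3: summation.}
Since $r+r'=M/(2n)+1$, we have $\sum_r(rr')^{-a}\le C(n/M)^{b+1/2}$. Summing also over $n=1,2,4,\dots,M/2$, we find that the linear terms have norm at most
\[
CN^{-b}\big(\sqrt{g_0}+\eta\delta+C_\eta M^{a-1}\delta\big).
\]
Choosing $\eta$ small and then $M$ large gives \eqref{step}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S4}

\subsection{Limit points}
Let $\su(t)=(2\pi t)^{-1/2}$, $\sk(t)=(2\pi)^{-1/2}t^{-3/2}$ and $\sq(t)=\int_t^\infty\sk$. Then $\sq*\su=1$. Decomposing the Brownian zero set at the excursion that straddles $c$ gives
\begin{equation}\label{uku}
\iint_{s<x<c<y<t}\su(x-s)\sk(y-x)\su(t-y)\,dx\,dy=\su(t-s).
\end{equation}
For $I=[s,t]$, let $\cZ_I$ be the restriction of a measure $\cZ$ to $\Delta_I=\Delta\cap I^2$. Write $\cZ_I(\varphi,\psi)=\int\varphi(x)\psi(y)\cZ_I(dx,dy)$ and $\Xi_I=\cZ_I((\cdot-s)^{-a},(t-\cdot)^{-a})$. We call a random measure $\cZ$ on $\Delta$ a \emph{renewal field} if it has the following properties.
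\begin{itemize}
\item[(R1)] It is stationary under diagonal shifts and has mean $\su(t-s)\,ds\,dt$. The $\cZ_I$ are independent for intervals with disjoint interiors.
\item[(R2)] For each $c$, a.s.\ on $\{s<c<t\}$,
\[
\cZ(ds,dt)=\iint_{x<c<y}\cZ(ds,dx)\,\sk(y-x)\,\cZ(dy,dt).
\]
\item[(R3)] $\|\Xi_I\|_p\le Ce^{C|I|}|I|^{-b}$ for some $C$ and all $I$.
\end{itemize}
For such a field put
\[
\cD=\cZ-\E\cZ,\qquad \cT_{[s,t]}=\cD_{[s,t]}(\sq(\cdot-s),\sq(t-\cdot)),\qquad V(t)=\E\cT_{[0,t]}^2 .
\]
By (R3), $V(t)\le Cte^{Ct}$.

\begin{lemma}\label{limit}
Consider a sequence with $\eps\to0$, $N\to\infty$ and $N/L_0$ bounded. Then $(\cZ_N)$ is tight, and every limit point is a renewal field. Along a convergent subsequence, $g(\lfloor tN\rfloor)\to\kappa^2V(t)/t$ for each $t>0$, and the first two moments of $\kappa N^{-3/2}S_N$ tend to those of $\cZ(\Delta_{[0,1]})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{ren}(i), $\E\cZ_N\to\su(t-s)\,ds\,dt$, which gives tightness. By Theorem~\ref{mom}, the lattice versions of $\Xi_I$ obey the bound in (R3). In particular the mean passes to the limit, and a limit point gives no mass to any fixed line. This gives (R1).

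The sites near the ends of $I$ contribute uniformly little to the mean of the lattice version of $\Xi_I$. So the lattice versions of $\Xi_I$, $\cT_I$ and $\cZ(\Delta_I)$ converge in law, and they are bounded in $L^p$. This gives (R3) and the statements about moments.

On the lattice, the identity in (R2) holds exactly with $W$ in the middle. The three factors are independent, so replacing $W$ by $K$ costs $O(\eps)$ in $L^1$. Insert a continuous cutoff that removes small values of $y-x$, pass to the limit, and remove the cutoff. This shows that the left side of (R2) dominates the right side. By \eqref{uku} the two sides have the same mean, so they are equal.
\end{proof}

\subsection{The second moment}
Let $V_0=0$, and for $\mu>0$ let
\[
V_\mu(t)=2\pi\int_0^\infty\frac{\mu^rt^{r+1}}{\Gamma(r+2)}\,dr .
\]
For functions on $I=[s,t]$, write $\hat\varphi(x)=\int_s^x\varphi(z)\su(x-z)\,dz$ and $\check\psi(y)=\int_y^t\su(z-y)\psi(z)\,dz$.

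\begin{proposition}\label{second}
Every renewal field has $V=V_\mu$ for some $\mu\ge0$. Moreover,
\begin{equation}\label{cov}
\E\big[\cD_I(\varphi_1,\psi_1)\cD_I(\varphi_2,\psi_2)\big]=\iint_{\Delta_I}\hat\varphi_1(x)\hat\varphi_2(x)V_\mu''(y-x)\check\psi_1(y)\check\psi_2(y)\,dx\,dy .
\end{equation}
\end{proposition}

\begin{proof}
Apply (R2) at $c\in(s,t)$ and expand $\cZ=\E\cZ+\cD$ on each side of $c$. Using $\sq*\su=1$ and $\sq(t-x)+\int_c^t\sk(y-x)\,dy=\sq(c-x)$, we get
\begin{equation}\label{chen}
\cT_{[s,t]}=\cT_{[s,c]}+\cT_{[c,t]}+Q,\qquad Q=\iint\mathcal A(dx)\,\sk(y-x)\,\mathcal B(dy).
\end{equation}
Here $\mathcal A(\psi)=\cD_{[s,c]}(\sq(\cdot-s),\psi)$ and $\mathcal B(\varphi)=\cD_{[c,t]}(\varphi,\sq(t-\cdot))$. The term $Q$ has mean zero given either $\cZ_{[s,c]}$ or $\cZ_{[c,t]}$. So $V$ is nondecreasing. Integrating out the parts of $I$ and $I'$ outside their intersection gives
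\begin{equation}\label{overlap}
\E[\cT_I\cT_{I'}]=V(|I\cap I'|).
\end{equation}

For $\psi\in C^1([s,c])$, the identity $\sq*\su=1$ gives $\psi(z)=-\int_z^c\check\psi'(y)\sq(y-z)\,dy$. Hence $\mathcal A(\psi)=-\int_s^c\check\psi'(y)\cT_{[s,y]}\,dy$, and by \eqref{overlap}
\[
\E[\mathcal A(\psi_1)\mathcal A(\psi_2)]=\int_{[0,c-s)}\check\psi_1(s+x)\check\psi_2(s+x)\,dV(x).
\]
The reflected formula holds for $\mathcal B$.

The kernel $\sk(y-x)$ is a positive mixture of the products $e^{-\lambda(c-x)}e^{-\lambda(y-c)}$, $\lambda>0$. Insert this into $\E Q^2$, apply the two formulas, and recombine using \eqref{uku}. Fubini's theorem applies by (R3), since $\sk(y-x)\le C_{s,t}(c-x)^{-a}(y-c)^{-a}$. The three terms of \eqref{chen} are orthogonal and $\su(t)^2=1/(2\pi t)$, so we obtain
\begin{equation}\label{Veq}
V(x+y)-V(x)-V(y)=\frac1{2\pi}\int_{[0,x)}\int_{[0,y)}\frac{dV(x')\,dV(y')}{x+y-x'-y'} .
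\end{equation}
Put $y=t-x$ and integrate over $x\in(0,t)$. The denominator cancels, which leaves
\[
tV(t)-2\int_0^tV=\frac1{2\pi}(dV*dV)([0,t)).
\]
For large $\lambda$ set $\Lambda(\lambda)=\lambda\int e^{-\lambda t}dV(t)$. Taking Laplace transforms gives $\Lambda'=-\Lambda^2/(2\pi\lambda)$. So either $\Lambda=0$, or $\Lambda=2\pi/\log(\lambda/\mu)$ for some $\mu>0$. This says that $V=V_\mu$.

Finally, for $C^1$ functions, $\cD_I(\varphi,\psi)=-\iint_{\Delta_I}\hat\varphi'(x)\check\psi'(y)\cT_{[x,y]}\,dx\,dy$. Together with \eqref{overlap} and $V_\mu(|I|)=\iint_{\Delta_I}V_\mu''(y-x)\,dx\,dy$, this gives \eqref{cov}. The formula identifies the measure $\E[\cZ\otimes\cZ]$, so it extends to all Borel functions dominated by multiples of the weights in $\Xi_I$.
\end{proof}

\subsection{Uniqueness}
\begin{proposition}\label{unique}
Two renewal fields $\cZ$ and $\cZ'$ with the same $\mu$ have the same law.
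\end{proposition}

\begin{proof}
Take the fields independent. We compare $\int\Phi\,d\cZ$ and $\int\Phi\,d\cZ'$ for bounded $\Phi\ge0$ supported in $\Delta_{[0,1]}$; other intervals are treated in the same way. Cut $[0,1]$ into $n$ blocks of length $\ell=1/n$. By iterating (R2), we write $\int\Phi\,d\cZ$ as a function of the $n$ block restrictions that is affine in each. We exchange these restrictions one at a time, in order.

When we exchange the block $I=[c,c+\ell]$, the blocks on its left come from $\cZ$ and those on its right from $\cZ'$. As a function of the measure $X$ placed on $\Delta_I$, the integral is $F_0+\int\Psi\,dX$. The pair $(F_0,\Psi)$ is independent of $(\cZ_I,\cZ_I')$, and
\[
0\le\Psi(x,y)\le\|\Phi\|_\infty(1+f(x))(1+\tilde f(y)),\qquad f(x)=\cZ_{[0,c]}(1,\sk(x-\cdot)),
\]
where $\tilde f$ is the reflected quantity built from $\cZ'$. For $x'<c<x<c+\ell$ we have $\sk(x-x')\le\ell^b(c-x')^{-a}(x-c)^{-a}$. Hence
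\[
1+f(x)\le(1+c^a\Xi_{[0,c]})\,\ell^b(x-c)^{-a}.
\]
The first factor is bounded in $L^p$ by (R3), and the same holds on the right. So for $X=\cZ_I$ or $\cZ_I'$, the variable $\xi=\int\Psi\,d(X-\E X)$ satisfies $\|\xi\|_p\le C\ell^{2b}\ell^{-b}=C\ell^b$.

Given $(F_0,\Psi)$, the first two moments of $\xi$ are the same for both choices of $X$, by \eqref{cov}. Expand a function in $C_b^3(\mathbb R)$ to second order around $F_0+\int\Psi\,d\E X$. The remainder is at most $C|\xi|^p$. The $n$ exchanges therefore change its expectation by at most $Cn\ell^{pb}$, which tends to $0$ because $pb>1$.
\end{proof}

\subsection{Identification of the limit}
We write $\cZ^\mu$ for the renewal field with parameter $\mu$. Clearly $\cZ^0=\su(t-s)\,ds\,dt$. We claim that $\cZ^\mu$ exists for every $\mu>0$ and that
\begin{equation}\label{ident}
\cZ^\mu=\sL^{\gamma+\log\mu}\quad\text{in law},
\end{equation}
where $\gamma$ is Euler's constant.

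Take the model of \cite{WY} in the critical window with parameter $\vartheta$. Use Gaussian disorder and a symmetric walk of variance one whose steps have support $\{0,\pm1,\pm2\}$. Then $\kappa=1$ and $W(m,n)=K(n-m)(1+\zeta_n)$, where the $\zeta_n$ are i.i.d.\ and centered with $\|\zeta_n\|_3\to0$. The measure of \cite{WY} has an extra factor $1+\zeta_m$ and spreads each atom over a lattice cell. Neither change affects the limit, so $\cZ_N\Rightarrow\sL^\vartheta$ by \cite[Theorem~1.1]{WY}.

Expanding in $\zeta$ and using \eqref{qu}, we find
\[
g(\ell)=\frac1\ell\sum_{1\le m\le n\le\ell}(1-q(m))^2\,\overline U_N(n-m),
\]
where $\overline U_N(n)=\sum_{r\ge0}\sum_{0=n_0<\dots<n_r=n}(\E\zeta_0^2)^{r+1}\prod_iu(n_i-n_{i-1})^2$. Put $\mu=e^{\vartheta-\gamma}$. By \cite[Theorem~1.4]{CSZ19}, in the form given in \cite[Section~2.5]{WY},
\begin{itemize}
\item $N\overline U_N(n)\le CV_\mu''(n/N)$ for $1\le n\le N$;
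\item $N\overline U_N(n)=V_\mu''(n/N)+o(1)$ uniformly for $\eta N\le n\le N$, for each $\eta>0$.
\end{itemize}
The first bound shows that $g(\ell)\le g_0$ for $\ell\le t_0N$, with $t_0>0$ small and $N$ large. So $N/L_0$ is bounded and Lemma~\ref{limit} applies. The two bounds together give $g(N)\to V_\mu(1)$, which proves \eqref{ident}.

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $v_\mu$ be the variance of $\cZ^\mu(\Delta_{[0,1]})$ divided by its squared mean. By \eqref{cov}, it increases continuously and strictly from $0$ to $\infty$. Define $\mu_*$ by $v_{\mu_*}=1$, and set $\vartheta_*=\gamma+\log\mu_*$.

For fixed $N$, both $g(N)$ and $\Var S_N$ vanish as $\eps\to0$. So $L_{0,j}$ and $L_j$ tend to infinity. If $N_j\to\infty$ and $N_j/L_{0,j}\to0$, every limit point has $\kappa^2V(t)\le g_0t$ for all $t$, which forces $\mu=0$. Along indices with $L_{0,j}=\infty$, this shows that $L_j=\infty$ eventually, and it proves the theorem.

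Now let all $L_{0,j}$ be finite. Every subsequence has a further subsequence along which $\cZ_{L_{0,j}}\Rightarrow\cZ^{\mu_0}$. Here $\mu_0>0$, because $\kappa^2V_{\mu_0}(1)\ge g_0$. Changing $N$ dilates $\cZ_N$, and $V_\mu(ct)/c=V_{c\mu}(t)$. So whenever $N_j\to\infty$ and $N_j/L_{0,j}\to c\in[0,\infty)$, we have
\[
\cZ_{N_j}\Rightarrow\cZ^{c\mu_0},\qquad \Var S_{N_j}/(\E S_{N_j})^2\to v_{c\mu_0}.
\]
It follows that $L_j/L_{0,j}\to\mu_*/\mu_0$. If $N_j/L_j\to r$, the limit is thus $\cZ^{r\mu_*}$, whatever the subsequence.
\end{proof}

The proof also shows that, for all sufficiently small $\eps$,
\begin{equation}\label{LL}
cL_0\le L\le CL_0 .
\end{equation}

\section{Proof of Theorem \ref{T2}}\label{S5}

\begin{lemma}\label{ext}
For the field $\cZ^\mu$, we have $\Xi_{[0,1]}\to0$ in probability as $\mu\to\infty$.
\end{lemma}

\begin{proof}
The mean of $\cZ^\mu$ does not depend on $\mu$, so it suffices to treat $\cZ^\mu(\Delta_{[0,1]})$. By dilation we take $\mu=1$ and study
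\[
Y=\cZ^1(\Delta_{[0,nt]})/\E\cZ^1(\Delta_{[0,nt]}).
\]
Since the mass is monotone in the interval, it is enough to show that $\limsup_n\E[Y\wedge1]\to0$ as $t\to\infty$. By the proof of \eqref{ident}, (R3) holds with $p=3$.

Cut $[0,nt]$ into blocks $I_1,\dots,I_n$ of length $t$. By (R2), $Y$ is an integral over \emph{skeletons}, which list the visited blocks and the first and last points $(x,y)$ in each. This defines a probability $\mathbb Q$ on pairs of a skeleton and an environment, whose second marginal is $Y\,d\PP$. Under $\mathbb Q$, the skeleton is that of the zero set of a Brownian bridge whose end times $s<s'$ have density proportional to $\su(s'-s)$. Given the skeleton, the blocks are independent. An unvisited block keeps its law, and a visited block has the Palm law $\E[\,\cdot\ \cZ^1(dx,dy)]/\E\cZ^1(dx,dy)$.

We distinguish $\PP$ from $\mathbb Q$ with the statistic $X=\sum_i\cT_{I_i}$. Under $\PP$ it is centered, with variance $nV_1(t)$. By \eqref{cov} and the monotonicity of $\su$, the Palm mean of $\cT_{I_i}$ is
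\[
\frac1{\su(y-x)}\iint_{x<z<z'<y}\su(z-x)V_1''(z'-z)\su(y-z')\,dz\,dz'\ \ge\ \su(y-x)V_1(y-x).
\]
Call a visited block \emph{wide} if $y-x\ge3t/4$, and let $\mathcal N$ be the number of wide blocks. The conditional mean of $X$ is at least $m_t\mathcal N$, where $m_t=\su(t)V_1(3t/4)$.

Let $Y_i$ be the part of $Y$ that comes from skeletons visiting $I_i$. The conditional variance of $X$ has $\mathbb Q$-mean at most $nV_1(t)+\sum_i\E[\cT_{I_i}^2Y_i]$. Averaging over the other blocks gives a weight at most $1+C\sqrt{nt}\,\sq(\cdot)$ at each end of $I_i$. Hence $\E[\cT_{I_i}^2Y_i]\le C_tn^{-1/2}\E[\cT_{I_i}^2\Xi_{I_i}]\le C_t'n^{-1/2}$.

Take $\lambda=\eta m_t\sqrt n/2$. Chebyshev's inequality gives
\[
\E[Y\wedge1]\le\PP(X>\lambda)+\mathbb Q(X\le\lambda)\le\frac{8V_1(t)+o_n(1)}{\eta^2m_t^2}+\mathbb Q(\mathcal N<\eta\sqrt n).
\]
By Stirling's formula $\log V_1(t)\sim t$, so $V_1(t)/m_t^2\to0$.

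The last probability does not depend on $t$, by Brownian scaling. It vanishes as $n\to\infty$ and then $\eta\to0$. Indeed, the bridge spans order $n$ blocks in probability, and its first half has density at most $\sqrt2$ with respect to Brownian motion. In that time Brownian motion hits zero in order $\sqrt n$ blocks, in probability. At its first zero in a block, the next block has conditional probability at least $c$ of being wide. Letting $n\to\infty$, $t\to\infty$ and $\eta\to0$ in this order finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Cut the positive integers into blocks of $N$ sites.

(i) Take $N=L-1$, or $N$ arbitrarily large if $L=\infty$. The Paley--Zygmund inequality gives $\PP(S_N\ge\frac12\E S_N)\ge\frac18$, and $\E S_N\ge cN^{3/2}$. Chains with at most $\eta\sqrt N$ jumps contribute at most $N(1+\eta\sqrt N)$ to $\E S_N$. Fix $\eta$ small. Then, with probability at least $1/16$, the sum of $Z_h$ over a block is at least $cN^{3/2}e^{\eta h\sqrt N}$. Let $i_1<i_2<\cdots$ be the blocks where this occurs, and put $i_0=0$. Since $W\ge K/2$, the chains from $0$ that visit exactly the blocks $i_1,\dots,i_r$ have total weight at least
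\[
\prod_{j\le r}ce^{\eta h\sqrt N}(i_j-i_{j-1})^{-3/2}.
\]
By the law of large numbers this grows exponentially once $h\sqrt N$ exceeds a constant. A final jump to $n$ costs only a power of $n$.

(ii) Let $\Xi_i^h=N^b\sum_{m\le n}y(m)^{-a}Z_h(m,n)x(n)^{-a}$, where the sum is over block $i$. For $0\le h\le1$, the bounds $W\le2K$ and \eqref{jump} give
\[
\sum_{n\ge1}Z_h(0,n)\le C_N\sum_{r\ge1}\ \sum_{0=i_0<\dots<i_r}\ \prod_{j=1}^rC(i_j-i_{j-1})^{-3/2}\,\Xi^h_{i_j}.
\]
Since $\frac34\cdot\frac32>1$, the left side has a finite moment of order $3/4$ as soon as $\E(\Xi_1^h)^{3/4}\le c_0$, for some constant $c_0>0$.

Take $N=\lfloor RL\rfloor$. By Theorem~\ref{T1} and Lemma~\ref{ext}, we can fix $R$ and then $\eps_0$ so that $\E(\Xi^0_1)^{3/4}\le c_0/2$. For $n\le N$ and small $h\sqrt N$,
\[
\E Z_h(0,n)-u(n)\le\sum_{j\ge1}(e^h-1)^ju^{*(j+1)}(n)\le Ch\sqrt N\,(1+n)^{-1/2}.
\]
So $\E(\Xi_1^h-\Xi_1^0)\le Ch\sqrt N$, and the criterion holds for $h\le cL^{-1/2}$.
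\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S6}

Constants now depend on $J$ and the law of $\omega$. Define $J^*$ by $\tanh J^*=e^{-2J}$, and likewise $H_x^*$. Kramers--Wannier duality gives $G(m,n)=e^{\tau(n-m)}\langle s_ms_n\rangle^*$. The right side is a correlation of boundary spins in the free half-plane model with couplings $H_x^*$ on the boundary edges $\{x-1,x\}$ and $J^*$ elsewhere. By Griffiths' inequality, $G$ decreases in $H$.

Let $\mathcal C(n)$ be $\langle s_0s_n\rangle^*$ when $H_x\equiv H_w$. In Appendix~\ref{AB} we derive
\begin{equation}\label{pure}
e^{\tau n}\mathcal C(n)=\frac A{\sqrt{\pi n}}+O(n^{-3/2}),\qquad A=\sinh2J\sqrt{\frac2{\sinh\tau}},\qquad \frac{A\sinh\tau}{\sinh2H_w}=e^J .
\end{equation}
Let $K$ have generating function $1-\sqrt{1-z}$. It is decreasing, and $\kappa=2^{-1/2}$. Its renewal function is $u_0(n)=(\pi n)^{-1/2}+O(n^{-3/2})$, which we extend by zero to $n<0$. Put
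\[
t_x=\tanh(H_x^*-H_w^*),\qquad w(n)=(1+|n|)^{-3/2}e^{-\tau\max(-n,0)}\quad(n\in\Z).
\]
Note that $w*w\le Cw$.

\subsection{Reduction to a weight field}
\begin{proposition}\label{red}
Suppose that $\sup_x|t_x|\le\eps$, with $\eps$ small. There is a weight field
\begin{equation}\label{series}
W(m,n)=K(n-m)(1+c_1t_n)+\sum_{j\ge2}\ \sum_{x_1,\dots,x_j\in(m,n]}c(m,x_1,\dots,x_j,n)\,t_{x_1}\cdots t_{x_j},
\end{equation}
with $c_1=2A\sinh\tau$ and deterministic coefficients satisfying
\[
|c(m,x_1,\dots,x_j,n)|\le C^jw(x_1-m)w(x_2-x_1)\cdots w(n-x_j),
\]
such that for all $m\le n$
\begin{equation}\label{GZ}
|G(m,n)-AZ(m,n)|\le C\eps Z(m,n)+Cw(n-m).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: a Dyson series.}
Relative to the model at $H_w$, the disorder multiplies the Boltzmann weight by $\prod_x(1+t_xs_{x-1}s_x)$, up to a constant. To each $x$ attach three \emph{ports} $x^-<x^+<x^0$, located at the sites $x-1$, $x$ and $x$. Order all ports lexicographically. Let $\Gamma$ be the antisymmetric matrix whose entry, for an increasing pair of ports, is the pure correlation of the two spins. Let $\Theta(x^-,x^+)=-\Theta(x^+,x^-)=t_x$, with all other entries zero.

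In a planar Ising model without field, the correlation of an ordered sequence of boundary spins is the Pfaffian of their pair correlations \cite{GBK}. Repeated sites are allowed, as one sees by adding pendant edges of infinite strength. These are the moments of Gaussian Grassmann variables $\xi$ with covariance $\Gamma$. As $x^-$ and $x^+$ are adjacent, the disorder inserts the factor $\exp\sum_xt_x\xi_{x^-}\xi_{x^+}$. Hence
\[
\langle s_ms_n\rangle^*=\sum_{j\ge0}\big[\Gamma(\Theta\Gamma)^j\big](m^0,n^0),\qquad m<n .
\]
This holds first in a finite box. It passes to the half-plane by dominated convergence, since Griffiths' inequality bounds the finite-volume pure correlations by $\mathcal C$.

Multiply each matrix entry by $e^{\tau d}$, where $d$ is the signed displacement between the locations of its ports. The series then equals $G(m,n)$, and the two entries of $\Theta$ at $x$ add up to $2t_x\sinh\tau$. By \eqref{pure}, the entry of $\Gamma$ between a port of $x$ and a port of $y$ becomes $Au_0(y-x)+R$, where
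\[
|R|\le Cw(y-x)e^{-\tau\max(x-y,0)/2}.
\]
Cut each term of the series at the factors $Au_0$. As kernels on $\Z$, with entrywise error bounds,
\begin{equation}\label{Gpath}
G=A(1+O(\eps w))\,\mathcal G\,(1+O(\eps w))+O(w),\qquad \mathcal G=\sum_{j\ge0}u_0(vu_0)^j=\sum_{j\ge0}(K+v)^j .
\end{equation}
Here $v$ is $A\sum_j\Theta(R\Theta)^j$, summed over the initial and final ports. It is a sum over \emph{detours}, that is, sequences $(x_1,\dots,x_j)$ with $j\ge1$. A detour has weight $t_{x_1}\cdots t_{x_j}$ times a translation invariant coefficient bounded by
\[
C^je^{-\tau B/2}\prod_iw(x_{i+1}-x_i),
\]
where $B$ is its total backward displacement. For $j=1$ the weight is $c_1t_{x_1}$. All these series converge absolutely for small $\eps$, as one sees by multiplying every kernel by $e^{-\tau(y-x)/2}$.

\medskip\noindent\textbf{Step 2: cut times.}
Thus $\mathcal G(m,n)$ is a sum over paths made of detours and of forward \emph{plain steps} of weight $K$. A plain step visits its endpoint, and a detour visits all its entries. Consider a time between two steps, or at either end of the path, when the path is at $x$. Call it a \emph{cut} if the starting point and all earlier visits are at most $x$, and all later visits exceed $x$.

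Let $W(m,n)$ be the total weight of the paths from $m$ to $n$ whose cuts are exactly the initial and final times. Such paths visit only $(m,n]$. Splitting a general path at its cuts gives
\begin{equation}\label{cuts}
\mathcal G=P_0+(1+P_1)Z(1+P_2).
\end{equation}
Here $P_0$, $P_1$ and $P_2$ sum over nonempty paths with no cut, with a cut only at the end, and with a cut only at the start, respectively.

Take a path with no interior cut, with $r$ plain steps and total backward displacement $B$. We claim that $r\le2B+1$. If a plain step leaves $x$ at a time that is not a cut, then the edge $(x,x+1)$ is crossed backward $n_x\ge1$ times. So it is crossed forward at most $n_x+1\le2n_x$ times. Since $\sum_xn_x=B$, the claim follows.

With $\lambda=e^{\tau/4}$ we get $e^{-\tau B/2}\le\lambda^{1-r}$. So in upper bounds we may give plain steps the weight $K/\lambda$. Now $K^{*r}(n)\le Cr^{5/2}n^{-3/2}$, which gives $\sum_r\lambda^{-r}K^{*r}\le Cw$. Hence the coefficients of the paths with no interior cut and successive factors $t_{x_1},\dots,t_{x_j}$, $j\ge1$, have total absolute value at most $C^jw(x_1-m)\cdots w(n-x_j)$.

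A path in $W$ with at most one factor $t$ has $B=0$. It is therefore one plain step, possibly followed by the detour $(n)$. This proves \eqref{series}. In particular $W=K(1+O(\eps))>0$. Every path in $P_0$, $P_1$ or $P_2$ contains a detour, so these kernels are $O(\eps w)$.

\medskip\noindent\textbf{Step 3: the end factors.}
By \eqref{Gpath}, \eqref{cuts} and reflection, \eqref{GZ} follows from the bound
\[
\sum_{m'}w(m'-m)Z(m',n)\le CZ(m,n)+Cw(n-m),\qquad m,n\in\Z,
\]
where $Z$ vanishes below the diagonal. We have $Z(i,j)\le(1+C\eps)^{j-i}$, which settles the case $m\ge n$.

Let $m<n$. For $m'>m$ we use $w(m'-m)\le CW(m,m')$, and these terms add up to at most $CZ(m,n)$. For $m'\le m$, we decompose at the jump from $i\le m$ to $j>m$ and use $W(i,j)\le CW(m,j)$. This gives
\[
Z(m',n)\le C(m-m'+1)(1+C\eps)^{m-m'}Z(m,n),
\]
which is summable against $w(m'-m)$.
\end{proof}

Restrict $(H,\sigma)$ to a small neighborhood of $(H_w,0)$. At that point $\partial_Ht_x=-1/\sinh2H_w$. Differentiating \eqref{series} term by term gives
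\begin{equation}\label{dH}
-C\le\partial_H\log W(m,n)\le-c .
\end{equation}
At $H=H_w$ we have $\sum_n\E W(0,n)=1+O(\sigma^2)$. So this sum equals $1$ at a unique $H=H_w+O(\sigma^2)$. By \eqref{GZ}, $\E G(0,n)$ grows exponentially exactly when the sum exceeds $1$. This value of $H$ is therefore $H_a(\sigma)$, and there $W$ is $C\sigma$-admissible for every $p$. Let $L$ be its correlation length.

\subsection{The correlation length}
Put $\theta^2=c_1^2\Var t_0$. By \eqref{pure}, $\theta\sim2e^J\sigma$.

\begin{lemma}\label{logL}
As $\sigma\to0$, $\theta^2\log L\to\pi$.
\end{lemma}

\begin{proof}
For a finite set $S=\{s_1<\dots<s_r\}$, let $F^S$ denote the component indexed by $S$ in the orthogonal (Hoeffding) decomposition of a function $F$ of $\omega$. We first show that
\begin{equation}\label{WS}
\|W^S(m,n)\|_\infty\le(C\sigma)^rw(s_1-m)w(s_2-s_1)\cdots w(n-s_r).
\end{equation}
The projection has norm at most $2^r$ on $L^\infty$. It kills the monomials in \eqref{series} that omit some $t_s$ with $s\in S$. Group the other monomials by the order $\varpi$ in which the sites of $S$ first appear, and sum the remaining indices using $w*w\le Cw$. Each $\varpi$ contributes at most $(C\sigma)^r$ times the product of $w$ along the tour $m,s_{\varpi(1)},\dots,s_{\varpi(r)},n$.

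Let $B_\varpi$ be the backward displacement of the tour. A gap between consecutive points of $S\cup\{m,n\}$ is either crossed backward or crossed exactly once. No step crosses two gaps of the second kind, because the tour visits all of $S$. So the product along the tour is at most $C^re^{-\tau B_\varpi/2}$ times the product of $w$ over the gaps. With $\varpi(0)=0$ we have $\sum_{i\le r}|\varpi(i)-\varpi(i-1)|\le r+2B_\varpi$. Hence $\sum_\varpi e^{-\tau B_\varpi/2}\le C^r$, which proves \eqref{WS}.

For a single site, \eqref{series} gives the sharper statement
\begin{equation}\label{W1}
W^{\{s\}}(m,n)=c_1(t_s-\E t_s)K(s-m)\mathbf 1_{n=s}+O(\sigma^2)w(s-m)w(n-s).
\end{equation}
By \eqref{qu} and independence,
\begin{equation}\label{TS}
T_{[1,N]}^S=\sum_{S_1,\dots,S_j}\ \sum_{1\le m_1<n_1\le m_2<\dots<n_j\le N}\ \prod_{i\le j}W^{S_i}(m_i,n_i)\prod_{i<j}u(m_{i+1}-n_i),
\end{equation}
where the first sum is over the partitions of $S$ into consecutive groups.

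Let $\bar u(d)=(\pi(1+d))^{-1/2}$. For $d\ge1$ we have $(u*K)(d)=(1+O(\sigma))u(d)$ and $(w*u*w)(d)\le C\bar u(d)$. Take $L^2$ norms in \eqref{TS} and extract a factor $\theta$ for each site. A gap $d$ between two singleton groups then contributes at most $u(d)+C\sigma\bar u(d)$. A gap inside a group contributes $Cw(d)$. The constants lost at the ends of a larger group can be charged to one of its internal gaps.

Fix a small $\eta>0$. For small $\sigma$, Lemma~\ref{ren}(i) now yields
\[
\|T^S_{[1,N]}\|_2\le C\theta^r\prod_{i<r}\big((1+\eta)\bar u+C_\eta w\big)(s_{i+1}-s_i).
\]
Summing the squares over $S$ gives
\[
g(N)\le C\theta^2\sum_{j\ge0}\Big(\theta^2\Big[\frac{(1+\eta)^2}\pi\log N+C_\eta\Big]\Big)^j.
\]
This tends to $0$ uniformly over $\theta^2\log N\le\pi(1-3\eta)$.

For the converse take $N=\lfloor\exp(\pi(1+10\eta)/\theta^2)\rfloor$ and $r=\lfloor\sigma^{-1/2}\rfloor$. Keep only the sets $S$ of size $r$ with $s_1\in[N/4,N/2]$ and all gaps in $[N^\eta,N^{1-\eta}]$. Consider the term of \eqref{TS} in which every group is a singleton and is replaced by the main term of \eqref{W1}. Its norm is $(1+o(1))\theta^r\prod_i(u*K)(s_{i+1}-s_i)$. Relative to it, all other terms together are at most $(1+C\sigma+CN^{-\eta})^{r+1}-1=o(1)$. Hence
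\[
g(N)\ge c\theta^2\Big(\theta^2\,\frac{1-5\eta}\pi\log N\Big)^{r-1}\longrightarrow\infty .
\]
So $\theta^2\log L_0\to\pi$, and \eqref{LL} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By \eqref{GZ}, $\sum_{1\le m\le n\le N}G(m,n)=A(1+O(\sigma))S_N+O(N)$. Thus the two sums have asymptotically the same relative variance when $N\to\infty$ with $N/L$ bounded. For fixed $N$ both relative variances vanish with $\sigma$. As in the proof of Theorem~\ref{T1}, it follows that $L(\sigma)/L\to1$. Lemma~\ref{logL} then gives the asymptotics of $\log L(\sigma)$. The scaling limit follows from Theorem~\ref{T1} and \eqref{GZ}, with normalizing constant $\kappa/A$.

By \eqref{dH}, lowering $H$ from $H_a$ by a small $h$ multiplies every weight by a factor between $e^{ch}$ and $e^{Ch}$. By Theorem~\ref{T2} and \eqref{GZ}, $G(0,n)$ is then a.s.\ bounded if $h\le c'L^{-1/2}$, and it grows exponentially if $h=C'L^{-1/2}$. Hence $H_a-H_q\asymp L^{-1/2}$.
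\end{proof}

\section{Proof of Theorem \ref{T4}}\label{S7}

Let $\omega_n=Y_n-Y_{n-1}$ and $z=e^{\beta_a}-1$, and let $p_n$ be the transition function of $X$. Expand $\prod_i(1+z\mathbf 1\{X_i=Y_i\})$. This shows that $(1-e^{-\beta_a})Z^Y_{\beta_a}$ is the partition function of
\[
W(m,n)=z\,p_{n-m}(Y_n-Y_m).
\]
Take $K(n)$ proportional to $p_n(0)\sim cn^{-3/2}$. Let $\chi$ and $\chi_\rho$ be the characteristic functions of one step of $X$ and of $Y$. For $\rho\le1/2$ we have $0\le\chi\le\chi_\rho$. Fourier inversion gives
\[
0\le1-p_n(x)/p_n(0)\le\min(1,C|x|^2/n).
\]
Since $\E|Y_n|^2=\rho n$, this implies \eqref{adm} with $p=3$ and $\eps=C\rho^{1/3}$.

It remains to bound $L$. Let $\omega_S$ be the product of the first coordinates of the $\omega_s$, $s\in S$. These variables are orthogonal, with $\E\omega_S^2=(\rho/3)^{|S|}$. If $S\subset(0,n]$ has $j$ elements, then
\[
\E[W(0,n)\omega_S]=z\Big(\frac{\mathrm i\rho}3\Big)^j\int_{[-\pi,\pi]^3}\chi(\xi)^n\chi_\rho(\xi)^{n-j}\sin^j\xi_1\,\frac{d\xi}{(2\pi)^3}.
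\]
This vanishes for odd $j$ and has sign $(-1)^{j/2}$ for even $j$. For $j=2$ its absolute value is at least $c\rho^2n^{-5/2}$. So if $S=\{s_1<\dots<s_{2r}\}$, all chains contribute to $\E[T_{[1,N]}\omega_S]$ with the same sign.

Take $r=\lfloor\log N\rfloor$ and $s_1\in[N/4,N/2]$. Require
\[
d_i=s_{2i}-s_{2i-1}\le N^{1/4},\qquad e_i=s_{2i+1}-s_{2i}\in[N^{1/2},N^{3/4}].
\]
Keep the chains in which each pair $\{s_{2i-1},s_{2i}\}$ is covered by its own jump, with both ends within distance $d_i$ of the pair. By \eqref{qu} and Lemma~\ref{ren}(i),
\[
|\E[T_{[1,N]}\omega_S]|\ge\prod_{i\le r}c\rho^2d_i^{-1/2}\prod_{i<r}ce_i^{-1/2}.
\]
Bessel's inequality gives $g(N)\ge c(c\rho^2\log N)^r(c\log N)^{r-1}$. For $N=\lfloor e^{C/\rho}\rfloor$ with $C$ large, this diverges as $\rho\to0$. The bound on $L$ follows from \eqref{LL}, and the convergence from Theorem~\ref{T1}.\qed

\appendix
\section{Renewal estimates}\label{AA}

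\begin{proof}[Proof of Lemma~\ref{ren}]
By \eqref{qu}, $\sum_{m\le n}u(m)\le1/q(n+1)\le C\sqrt{1+n}$. Differentiating generating functions gives
\begin{equation}\label{nu}
nu(n)=\sum_{m=1}^nmk(m)\,(u*u)(n-m).
\end{equation}
Let $U_n=\max_{m\le n}\sqrt{1+m}\,u(m)$. Then $(u*u)(m)\le CU_n$ for $m\le n$, and $\sum_{m\le n}(u*u)(m)\le Cn$. Splitting \eqref{nu} at $m=\xi n$ gives $U_n\le C\sqrt\xi\,U_n+C/\sqrt\xi$. Taking $\xi$ small shows that $U_n\le C$.

As $n\to\infty$ and $\eps\to0$, we have $\sum_mk(m)(1-e^{-\lambda m/n})\sim2c_K\sqrt{\pi\lambda/n}$. By the continuity theorem for Laplace transforms, $n^{-1}\sum_m(u*u)(m)\delta_{m/n}$ converges vaguely to $dx/(4\pi c_K^2)$. Since $u*u$ is bounded, \eqref{nu} gives $\sqrt n\,u(n)\to1/(2\pi c_K)$. This proves (i).

Fix $\xi\le1/2$, and compare the sums over $x$ that define $e(d,y)$ and $u(d)q(y)=u(d)\sum_{x\ge0}k(x+y)$. For $x\le\xi d$ we have $u(d-x)\le C(1+d)^{-1/2}$. If $d$ is large and $\eps$ is small, we also have $|u(d-x)-u(d)|\le C\xi(1+d)^{-1/2}$. The terms with $x>\xi d$ contribute at most $C(1+d)^{1/2}(\xi d+y)^{-3/2}$ to the first sum and $C(1+d)^{-1/2}(\xi d+y)^{-1/2}$ to the second. Taking $\xi=1/2$ gives (ii). Taking $\xi$ small and then $M_0$ large gives (iii).
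\end{proof}

\section{The pure Ising model at its wetting point}\label{AB}

We derive \eqref{pure} by the classical transfer matrix method \cite{SML,Ab}. On a strip of rows $0,\dots,R$ of the dual lattice, the transfer matrix along the wall is proportional to
\[
\mathsf T=\mathsf B^{1/2}\mathsf A\mathsf B^{1/2},\qquad \mathsf A=\exp\Big(H_w\mathsf X_0+J\sum_{y\ge1}\mathsf X_y\Big),\qquad \mathsf B=\exp\Big(J^*\sum_y\mathsf Z_y\mathsf Z_{y+1}\Big),
\]
where $\mathsf X_y$ and $\mathsf Z_y$ are Pauli matrices. Let $\gamma_{2y}=\mathsf X_0\cdots\mathsf X_{y-1}\mathsf Z_y$ and $\gamma_{2y+1}=\mathsf X_y\gamma_{2y}$. Conjugation by $\mathsf A$ rotates each pair $(\gamma_{2y},\gamma_{2y+1})$ hyperbolically by $2J$, or by $2H_w$ if $y=0$. Conjugation by $\mathsf B$ rotates each pair $(\gamma_{2y+1},\gamma_{2y+2})$ by $-2J^*$.

So conjugation by $\mathsf T$ acts on the span of the $\gamma$'s as a positive definite symmetric matrix $\mathsf R$. Changing the signs of the odd coordinates turns $\mathsf R$ into its inverse. The even block $\sJ$ of $\mathsf R$ is therefore a restriction of $(\mathsf R+\mathsf R^{-1})/2$.

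Let $\Omega$ be the top unit eigenvector of $\mathsf T$. It is annihilated by each eigenvector of $\mathsf R$ with eigenvalue above $1$. So if $\sJ f=(\cosh\lambda)f$ with $\lambda\ge0$, then $\sum_yf_y\gamma_{2y}\Omega$ is an eigenvector of $\mathsf T$ whose eigenvalue is $e^{-\lambda}$ times the top one. The map $f\mapsto\sum_yf_y\gamma_{2y}\Omega$ is an isometry on real vectors, and $\gamma_0$ is the boundary spin. Letting $R\to\infty$, we get
\[
\mathcal C(n)=\big[\exp(-n\operatorname{arccosh}\sJ)\big]_{00},
\]
where $\sJ$ is now the Jacobi matrix with entries
\begin{gather*}
\sJ_{00}=\cosh2H_w,\qquad \sJ_{01}=-\sinh2H_w\sinh J^*,\qquad \sJ_{y,y+1}=-\tfrac12\quad(y\ge1),\\
\sJ_{yy}=1+\cosh\tau+\mathbf 1_{y=1}(\cosh2H_w-\cosh2J)\sinh^2J^*\quad(y\ge1).
\end{gather*}

Write $S=\sinh2J$ and $E=e^{-2J}$. The definitions of $H_w$, $J^*$ and $\tau$ give
\[
\cosh2H_w-\cosh\tau=E\sinh\tau,\qquad \sinh^22H_w=2S^2E\sinh\tau,\qquad \sinh^2J^*=\frac E{2S}.
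\]
It follows that $f=(f_0,1,1,\dots)$, with $f_0=(S/\sinh\tau)^{1/2}$, solves $\sJ f=(\cosh\tau)f$.

For $z=\cosh\tau-(1-\zeta)^2/(2\zeta)$ with $|\zeta|<1$, solving the recursion with $f_y=\zeta^{y-1}$ for $y\ge1$ gives
\[
\big[(\sJ-z)^{-1}\big]_{00}=\frac{2\zeta f_0F(\zeta)}{(1-\zeta)\big(1+(1-\zeta)f_0F(\zeta)\big)},\qquad F(\zeta)=f_0+\frac{1-\zeta}{2\zeta|\sJ_{01}|}.
\]
This rational function has no pole in $(0,1)$ and behaves like $2f_0^2/(1-\zeta)$ at $\zeta=1$. Hence the spectral measure has no mass at or below $\cosh\tau$. In the variable $\xi$ given by $z=\cosh\tau+1-\cos\xi$, its density near $\xi=0$ is $2f_0^2/\pi+O(\xi^2)$. Since $\operatorname{arccosh}z=\tau+\xi^2/(2\sinh\tau)+O(\xi^4)$, Laplace's method gives the first formula in \eqref{pure}, with $A=f_0^2\sqrt{2\sinh\tau}$. The other two follow from the identities above.

\end{document}
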